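\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}

\begin{document}
\sloppy
\title{Mass, Harmonic Forms, and a\\ Penrose Inequality in Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hein--LeBrun formula for the mass of an ALE K\"ahler surface is shown to be the equality case of an inequality satisfied by every ALE Riemannian metric on the same manifold. Applications include a sharp Penrose inequality involving $2$-dimensional cycles, valid on all asymptotically Euclidean $4$-manifolds with definite intersection form, and a positive mass theorem for blow-ups of Ricci-flat ALE K\"ahler surfaces.
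\end{abstract}

\section{Introduction}

The positive mass theorem \cite{SY,Sch,Wit} says that an asymptotically Euclidean manifold with non-negative scalar curvature has non-negative mass. Hawking and Pope \cite{HP} conjectured that the same should hold for $4$-manifolds which are only asymptotic to a quotient $\R^4/\Gamma$. Their {\em generalized positive action conjecture} is true in the presence of a spin structure with a $\Gamma$-invariant spinor at infinity \cite{Nak,Dahl}. In general it is false: LeBrun \cite{Le88} found scalar-flat K\"ahler metrics of negative mass on the line bundles ${\mathcal O}(-k)\to \C{\mathbb P}_1$, $k\geq 3$.

To describe what is known beyond this, let us fix some terminology. Throughout, $X$ is a connected oriented $4$-manifold which, outside a compact set, has been identified with the complement of a ball in $\C^2/\Gamma$. Here $\Gamma\subset U(2)$ is a finite group acting freely on $S^3$. A smooth metric $g$ on $X$ is {\em asymptotically locally Euclidean}, or ALE, if its scalar curvature $s$ is integrable and
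$$\partial^j (g-\delta)=O(r^{-q-j}),\qquad j=0,1,2,$$
for some $q>1$. When $\Gamma$ is trivial, $g$ is {\em asymptotically Euclidean}. The mass is
$$m=\frac{1}{12\pi^2}\lim_{r\to\infty}\int_{S_r/\Gamma}(\partial_j g_{jk}-\partial_k g_{jj})\,n^k\,da .$$
Since $H^2_c(X,\R)\to H^2(X,\R)$ is an isomorphism, $H^2(X,\R)$ carries a non-degenerate intersection form, whose number of positive directions we denote by $b^+$.

Hein and LeBrun \cite{HL,Le19} discovered that, when $g$ is K\"ahler,
\begin{equation}\label{hl}
m=-\frac{1}{3\pi}\,c_1\cdot[\omega]+\frac{1}{12\pi^2}\int_X s\,d\mu ,
\end{equation}
where $\omega$ is the K\"ahler form. This explains the negative-mass examples. It also has a striking consequence when $\Gamma$ is trivial. In that case $X$ is a blow-up of $\C^2$, its canonical class is represented by a compact divisor $D$, and $s\geq 0$ implies
\begin{equation}\label{pen}
m\geq \frac{1}{3\pi}\,{\rm Area}(D).
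\end{equation}
This resembles the Riemannian Penrose inequality \cite{BL}, except that $D$ has codimension two. Ghosh \cite{Gh} has recently extended these results to almost-K\"ahler manifolds. All of this work starts from a metric compatible with a symplectic form, and so leaves open the following:

\begin{problem}\label{p1}
Are (\ref{hl}) and (\ref{pen}) special cases of inequalities which hold for all Riemannian metrics on these manifolds, and for which the scalar-flat K\"ahler metrics are the extremals?
\end{problem}

Even the sign of the mass is in question. A blow-up of a Ricci-flat ALE K\"ahler surface has no spin cover, so the results of \cite{Nak,Dahl} do not apply to it.

\begin{problem}\label{p2}
Does the generalized positive action conjecture hold on all blow-ups of Ricci-flat ALE K\"ahler surfaces?
\end{problem}

This paper answers both questions affirmatively. The role of the K\"ahler form is taken over by a self-dual harmonic $2$-form $\omega$, which may well have zeroes, and both the scalar curvature in (\ref{hl}) and the area in (\ref{pen}) are weighted by $|\omega|/\sqrt2$. We will also see that (\ref{pen}) becomes false for general metrics if this weight is omitted.

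The method comes from LeBrun's work on compact manifolds \cite{Le97,Le02}. He perturbs the Seiberg--Witten equations by a large multiple of a self-dual harmonic form $\omega$, obtains in the limit a curvature estimate weighted by $|\omega|$, and then rescales the metric by $|\omega|$. On an ALE manifold, the mass enters such an estimate as a boundary term. The estimate makes no assumption on the sign of $s$, so we are free to apply it to auxiliary metrics, and this is how the area of a cycle will appear.

Two other antecedents should be mentioned. Our estimate is a $4$-dimensional counterpart of the inequalities of Stern \cite{St} and Bray--Kazaras--Khuri--Stern \cite{BKKS} for harmonic $1$-forms in dimension $3$. And the cycles we find are analogues of the pseudo-holomorphic subvarieties which Taubes \cite{Ta} constructs in the complement of the zero set of a harmonic form on a compact manifold. Neither result is used in the proofs.

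\section{Harmonic $2$-Forms}\label{harm}

In this section we introduce the two quantities which replace the total scalar curvature in (\ref{hl}) and the area in (\ref{pen}). Our conventions are those of \cite{Le02}. Thus $\Delta=d^*d$, and the Euclidean K\"ahler form $\omega_0$ has length $\sqrt2$.

We will use the following standard facts about an operator of Dirac type on an ALE $4$-manifold \cite{LM,Bar}. A solution on the end satisfies scale-invariant interior estimates on the annuli $R<r<2R$. Moreover, the Euclidean model has no homogeneous solutions with degree in $(-3,0)$. The operator is therefore Fredholm on weighted Sobolev spaces for weights in this interval, and a solution which is $O(r^{-\epsilon})$ for some $\epsilon>0$ is $O(r^{-3+\epsilon})$ for every $\epsilon>0$.

\begin{lem}\label{decay}
Let $\eta\in L^2+L^4$ be a closed $2$-form on an ALE manifold $(X,g)$ which is either self-dual or anti-self-dual. Then $\int_X\eta\wedge\eta=[\eta]^2$. In particular, if $b^+(X)=0$ and $\eta$ is self-dual, then $\eta=0$.
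\end{lem}
\begin{proof}
We have $(d+d^*)\eta=0$, and the average of $|\eta|$ over $R<r<2R$ is $O(R^{-1})$. Hence $\eta=O(r^{-1})$, and so $\eta=O(r^{-5/2})$. Radial integration from infinity gives $\eta=d\alpha$ on the end, with $\alpha=O(r^{-3/2})$. If $\chi$ is a cut-off function equal to $1$ near infinity, then $\eta-d(\chi\alpha)$ is a compactly supported representative of $[\eta]$. Since $\alpha\wedge\eta=O(r^{-4})$, the claim follows from Stokes' theorem.
\end{proof}

\begin{defn}
A {\em fundamental form} of $(X,g)$ is a closed self-dual $2$-form $\omega$ such that $\omega-\omega_0\in L^2+L^4$ on the end. Let $Z$ be its zero set, and let $\hat X=X-Z$. We define
$$\K(g)=\frac{1}{\sqrt2}\int_{\hat X}\left(s|\omega|+\frac{|\nabla\omega|^2}{|\omega|}\right)d\mu .$$
\end{defn}

A fundamental form is bounded, by the interior estimates, so $\K(g)$ is a well-defined element of $(-\infty,\infty]$. When $b^+=0$, Lemma \ref{decay} shows that there is at most one fundamental form. On the manifolds of interest here, its existence and the finiteness of $\K(g)$ will be part of Theorem \ref{est}.

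If $g$ is K\"ahler with K\"ahler form $\omega$, then $\K(g)=\int s\,d\mu$. If $s\geq0$, then $\K(g)\geq 0$. In the latter case, $\K(g)=0$ forces $|\omega|$ to be locally constant on $\hat X$, so that $Z=\emptyset$, $\nabla\omega=0$, and $s=0$. Thus
\begin{equation}\label{rigid}
s\geq 0\mbox{ and }\K(g)=0\quad\Longrightarrow\quad (g,\omega)\mbox{ is scalar-flat K\"ahler.}
\end{equation}

Now set $u^2=|\omega|/\sqrt2$, and consider the metric
$$\hat g=u^2g$$
on $\hat X$. This metric gives $\omega$ constant length $\sqrt2$, so that $\omega=\hat g(J\cdot,\cdot)$ for an almost-complex structure $J$, and $(\hat X,\hat g,J)$ is almost-K\"ahler. Let $\rho$ be its Chern--Ricci form; that is, $-i\rho$ is the curvature of the canonical Hermitian connection on the anti-canonical bundle.

\begin{prop}\label{local}
On $\hat X$, one has
$$\frac{1}{\sqrt2}\left(s|\omega|+\frac{|\nabla\omega|^2}{|\omega|}\right)d\mu=2\rho\wedge\omega-3\,\Delta(u^2)\,d\mu .$$
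\end{prop}
\begin{proof}
Put $w=W_+(\omega,\omega)/|\omega|^2$, where $W_+$ is the self-dual Weyl curvature. Substituting $|\omega|^2=2u^4$ into the Weitzenb\"ock formula
$$0=\frac12\Delta|\omega|^2+|\nabla\omega|^2-2W_+(\omega,\omega)+\frac s3|\omega|^2$$
gives
\begin{equation}\label{first}
\left(s+\frac{|\nabla\omega|^2}{|\omega|^2}\right)u^2=\left(\frac23s+2w\right)u^2-2u\Delta u+6|du|^2 .
\end{equation}
For the almost-K\"ahler metric $\hat g$, Blair's formula \cite{Bl} reads
$$2\rho\wedge\omega=\left(\hat s+\frac12|\hat\nabla\omega|_{\hat g}^2\right)d\hat\mu .$$
By (\ref{first}), applied to $\hat g$, the right-hand side equals $(\frac23\hat s+2\hat w)d\hat\mu$. But $\hat s=u^{-3}(6\Delta u+su)$, $\hat w=u^{-2}w$, and $d\hat\mu=u^4d\mu$. Hence
$$2\rho\wedge\omega=\left[\left(\frac23s+2w\right)u^2+4u\Delta u\right]d\mu .$$
Subtract this from (\ref{first}), and use $\Delta(u^2)=2u\Delta u-2|du|^2$.
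\end{proof}

Recall that the {\em comass} of a $2$-form is the supremum of its values on orthonormal pairs of vectors. The previous identity shows that $\K$ is an affine function of $\omega$ under a large class of deformations.

\begin{prop}\label{affine}
Let $\omega$ be a fundamental form of $(X,g)$, and let $\beta$ be a closed $2$-form with compact support in $\hat X$ and with $\hat g$-comass less than $1$. Then there are smooth metrics $g_\pm$ on $X$, equal to $g$ outside the support of $\beta$, which have $\omega\pm\beta$ as fundamental forms and satisfy
$$\K(g_\pm)=\K(g)\pm2\int\rho\wedge\beta .$$
\end{prop}
\begin{proof}
For $|t|\leq1$, the closed form $\omega_t=\omega+t\beta$ satisfies $\omega_t(v,Jv)>0$ for all $v\neq0$, and so is symplectic on $\hat X$. Polar decomposition with respect to $\hat g$ yields a smooth family of $\omega_t$-compatible almost-complex structures $J_t$, with $J_t=J$ wherever $t\beta=0$. Set
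$$g_t=u^{-2}\,\omega_t(\cdot,J_t\cdot).$$
This agrees with $g$ outside the support of $\beta$, and so extends smoothly to $X$. The form $\omega_t$ is self-dual for $g_t$, with length $\sqrt2u^2$. Let $g_\pm=g_{\pm1}$.

The homotopy $J_t$ gives isomorphisms between the anti-canonical bundles which are the identity outside the support of $\beta$. Hence $\rho_t=\rho+d\alpha_t$, where $\alpha_t$ has compact support in $\hat X$. Likewise, the $4$-forms $\Delta(u^2)d\mu=-d\star d(u^2)$ for $g_t$ and for $g$ differ by the derivative of a compactly supported form. Proposition \ref{local} and Stokes' theorem therefore give
$$\K(g_t)=\K(g)+2\int(\rho_t\wedge\omega_t-\rho\wedge\omega)=\K(g)+2t\int\rho\wedge\beta ,$$
as claimed.
\end{proof}

Our second quantity is defined in terms of the same forms $\beta$.

\begin{defn}
For $E\in H^2(X,\R)$, the {\em weighted area} of $E$ is
$$\A(E)=\sup_\beta\ E\cdot[\beta],$$
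where $\beta$ ranges over the closed $2$-forms with compact support in $\hat X$ and $\hat g$-comass at most $1$.
\end{defn}

The name is justified by the usual duality between cycles and calibrations \cite{Fed,Sul}. Say that a $2$-dimensional current $T$ on $\hat X$ {\em represents} $E$ if $T(\beta)=E\cdot[\beta]$ for every closed compactly supported $\beta$. Such a current is a real cycle in $\hat X$, although its support may run into $Z$. Its $\hat g$-area is
$$\frac{1}{\sqrt2}\int|\omega|\,d\|T\|_g ,$$
and this is evidently at least $\A(E)$. Conversely, if $\A(E)<\infty$, the Hahn--Banach theorem extends $\beta\mapsto E\cdot[\beta]$ to a current of $\hat g$-area exactly $\A(E)$. Thus {\em $\A(E)$ is the least $\hat g$-area of a real cycle representing $E$.}

If $Z$ is empty or a finite union of circles, then $\A(E)>0$ for every $E\neq0$. Indeed, a closed surface on which $E$ is non-zero can be pushed off $Z$, and we may take $\beta$ to be a multiple of its Thom form.

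If $(g,\omega)$ is K\"ahler, then $\hat g=g$, and
\begin{equation}\label{calib}
\A(E)\geq|E\cdot[\omega]| .
\end{equation}
To see this, write $\omega=d\alpha$ on the end, with $\alpha=O(r)$, and replace $\omega$ there by $d(\chi\alpha)$, where $\chi$ decreases from $1$ to $0$ so slowly that $r|d\chi|\leq\epsilon$. The result has comass $1+O(\epsilon)$. In particular, if $E$ is dual to a compact effective divisor, then $\A(E)$ is just the area of that divisor.

One might hope to work with ordinary area instead. However, this is ruled out by examples as simple as the following.

\begin{prop}\label{example}
The blow-up of $\C^2$ at a point carries asymptotically Euclidean metrics with $s\geq0$ for which every compact real cycle homologous to the exceptional curve has area strictly greater than $3\pi m$.
\end{prop}
\begin{proof}
Let $g$ be the Burns metric \cite{Le88}. This is scalar-flat K\"ahler and $U(2)$-invariant, and by (\ref{hl}) the exceptional curve $D$ has area $3\pi m(g)$. Let $p:X\to D$ be the bundle projection, and set $\gamma=p^*(\omega|_D)$. Away from $D$,
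$$\omega=dx\wedge\theta+x\gamma ,$$
where $\theta$ is a multiple of the Hopf connection form, $d\theta=\gamma$, and $x\geq1$ is a proper function with $D=\{x=1\}$. The closed form $\gamma$ thus has point-wise comass $1/x$.

Let $h$ be the Green's potential of the area measure of $D$. Then $h$ is positive and harmonic on $X-D$, is $O(r^{-2})$ at infinity, and tends to $\infty$ along $D$ because $D$ has codimension two. Hence
$$\lambda_\epsilon=\inf_{\{x\leq1+\epsilon\}}h\longrightarrow\infty\quad\mbox{as }\epsilon\to0 .$$
Let $F$ be a smooth, concave, non-decreasing function with $F(t)=t$ for $t\leq1$ which is constant for $t\geq2$. Then $v=F(h/\lambda_\epsilon)$ is smooth and positive, $\Delta v\geq0$, and $v\geq1$ where $x\leq1+\epsilon$. The metric $g_\epsilon=(1+\epsilon v)^2g$ therefore has $s\geq0$, and $(1+\epsilon)\gamma$ has $g_\epsilon$-comass at most $1$. Every cycle homologous to $D$ consequently has $g_\epsilon$-area at least $3\pi(1+\epsilon)m(g)$. On the other hand, $v=h/\lambda_\epsilon$ near infinity, so
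$$m(g_\epsilon)=m(g)+O(\epsilon/\lambda_\epsilon)<(1+\epsilon)\,m(g)$$
for all small $\epsilon$.
\end{proof}

We now describe the manifolds to which our results apply.

\begin{defn}\label{adm}
We call $X$ {\em admissible} if $X=X_0\#N$, where
\begin{itemize}
\item $X_0$ contains the end, has $b_1=b^+=0$, and carries an almost-complex structure which agrees with that of $\C^2/\Gamma$ near infinity; and
\item $N$ is a smooth, closed, connected, oriented $4$-manifold with $b^+=0$.
\end{itemize}
By Donaldson's theorem \cite{Don}, $H^2(N,{\mathbb Z})/{\rm torsion}$ then has a basis $E_1,\ldots,E_k$ with $E_i\cdot E_j=-\delta_{ij}$. We call any class $E=\sum\pm E_j$ a {\em total exceptional class}; if $k=0$, this means that $E=0$.
\end{defn}

Every ALE K\"ahler surface is a resolution of a deformation of a quotient singularity \cite{HRS}, and so has $b_1=b^+=0$ and may serve as $X_0$. Taking $X_0=\C^2$, we see that every asymptotically Euclidean $4$-manifold with definite intersection form is admissible for a suitable orientation. Our main result is as follows.

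\begin{main}\label{A}
Let $X=X_0\#N$ be admissible, and let $E$ be a total exceptional class. Then every ALE metric $g$ on $X$ has a unique fundamental form $\omega$, and
$$m\ \geq\ -\frac{1}{3\pi}\,c_1(X_0)\cdot[\omega]+\frac{1}{3\pi}\max\Big(\A(E),\,|E\cdot[\omega]|\Big)+\frac{1}{12\pi^2}\,\K(g).$$
\end{main}

\section{Seiberg--Witten Estimates}\label{key}

Let $\mathfrak c$ be a spin$^c$ structure on $X$ which has been identified, near infinity, with the one determined by the complex structure of $\C^2/\Gamma$. We will say that $\mathfrak c$ is {\em standard at infinity}. Let $\V_\pm$ be its spinor bundles, let $L$ be their determinant line bundle, and let $c_1(\mathfrak c)\in H^2(X,\R)$ be the first Chern class of $L$. Fix a unitary connection $A_0$ on $L$ which is the standard flat one near infinity. Then $iF_{A_0}$ is a compactly supported representative of $2\pi c_1(\mathfrak c)$.

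As in \cite{Le02}, the natural quadratic map $\sigma:\V_+\to\Lambda^+$ satisfies
\begin{equation}\label{sigma}
|\sigma(\Phi)|^2=\frac18|\Phi|^4,\qquad|\nabla\sigma(\Phi)|^2\leq\frac12|\Phi|^2|\nabla_A\Phi|^2
\end{equation}
for any unitary connection $A$ on $L$.

On $\C^2$ there is a constant $U(2)$-invariant section of $\V_+$, of length $2$, which $\sigma$ maps to $\omega_0$. Transplant it to the end of $(X,g)$ by means of the orthonormal frame $g^{-1/2}\partial/\partial x^j$, and extend it to a smooth section $\Phi_0$ of $\V_+$. Then $\nabla_{A_0}\Phi_0=O(r^{-1-q})$ belongs to $L^2$, and $\sigma(\Phi_0)-\omega_0=O(r^{-q})$ belongs to $L^4$.

Extend $r$ to a positive function on $X$, and let $\mathcal H$ be the completion of $C^\infty_c(\V_+)$ in the Hilbert norm
$$\|\xi\|^2=\int_X\left(|\nabla_{A_0}\xi|^2+r^{-2}|\xi|^2\right)d\mu .$$
The Sobolev inequality
\begin{equation}\label{sob}
\|f\|_{L^4}\leq C\|df\|_{L^2}\qquad(f\in L^4,\ df\in L^2)
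\end{equation}
holds on any ALE $4$-manifold, so that ${\mathcal H}\subset L^4$. The Dirac operator
$$D_{A_0}:{\mathcal H}\to L^2(\V_-)$$
is Fredholm, since $\mathcal H$ has weight $-1$. The ALE metrics form a convex set, so its index does not depend on $g$. We call it the {\em index of $\mathfrak c$}.

If $A-A_0$ has compact support and $\Phi=z\Phi_0+\xi$, with $z\in\C$ and $\xi\in\mathcal H$, then Witten's identity \cite{Wit,Bar,LP} takes the form
\begin{equation}\label{witten}
\int_X\left(|\nabla_A\Phi|^2+\frac s4|\Phi|^2-|D_A\Phi|^2\right)d\mu=12\pi^2m\,|z|^2+2\int_X iF_A\wedge\sigma(\Phi).
\end{equation}
Indeed, this is the integrated Weitzenb\"ock formula for $D_A$. Since $A$ is trivial on the universal cover of the end, the boundary term is the same as in the spin case.

\begin{lem}\label{index}
Let $X=X_0\#N$ be admissible, and let $E$ be a total exceptional class. Then $X$ has spin$^c$ structures $\mathfrak c_\pm$, standard at infinity and of non-negative index, with $c_1(\mathfrak c_\pm)=c_1(X_0)\mp E$.
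\end{lem}
\begin{proof}
Consider first the spin$^c$ structure on $X_0$ defined by the almost-complex structure, and use a Hermitian metric which is Euclidean near infinity. We may then take $\Phi_0$ to have constant length on all of $X_0$. Clifford multiplication on $\Phi_0$ gives real isomorphisms $\Lambda^0\oplus\Lambda^+\cong\V_+$ and $\Lambda^1\cong\V_-$. Up to constant factors and a compactly supported term of order zero, these turn the Dirac operator into
$$(f,\eta)\longmapsto df+d^*\eta .$$
An element of the cokernel of this operator is a $1$-form $a\in L^2$ with $d^*a=0$ and $d^+a=0$. The interior estimates give $a=O(r^{-2})$ and $da=O(r^{-3})$, so
$$\int|da|^2d\mu=-\int da\wedge da=0 .$$
Since $b_1(X_0)=0$, we have $a=df$, where $f$ is harmonic and has a limit at infinity. Thus $a=0$, and the index is non-negative.

Now $\mp E$ is characteristic for the intersection form of $N$, and so is the first Chern class of a spin$^c$ structure on $N$. By excision \cite{GL}, taking the connected sum with this structure changes the index by $(E^2-\tau(N))/8$, where $\tau$ is the signature. But $E^2=-k=\tau(N)$.
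\end{proof}

In \cite{Le97,Le02}, one solves the perturbed Seiberg--Witten equations
$$D_A\Phi=0,\qquad iF_A^++\sigma(\Phi)=t\omega ,$$
and lets $t\to\infty$. The effect of the second equation is to drive $\sigma(\Phi)/t$ towards a closed form, while contributing a term of favorable sign to the Weitzenb\"ock formula. We will obtain both effects from a finite-dimensional truncation of that equation. Solutions then come from the Borsuk--Ulam theorem, in the spirit of Furuta's finite-dimensional approximation \cite{Fur}.

Choose a sequence $a_1,a_2,\ldots$ which is dense in the space of smooth compactly supported $1$-forms. Set $\varpi=|s|+r^{-5}$, so that $\varpi$ is positive, continuous, and in $L^1\cap L^2$. For $\Phi=z\Phi_0+\xi$, define
$${\mathcal N}(\Phi)=|z|^2+\int_X\varpi|\Phi|^2d\mu .$$

\begin{lem}\label{solve}
Suppose that $\mathfrak c$ has non-negative index. For each positive integer $n$, there are a smooth spinor $\Phi=z\Phi_0+\xi$, with $\xi\in\mathcal H$ and ${\mathcal N}(\Phi)=1$, and a connection $A$, with $A-A_0$ compactly supported, such that
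\begin{eqnarray}
D_A\Phi&=&0,\label{dir}\\
iF_A&=&iF_{A_0}-n\sum_{j=1}^n\left(\int_Xda_j\wedge\sigma(\Phi)\right)da_j .\label{curv}
\end{eqnarray}
\end{lem}
\begin{proof}
Identify the space of spinors $z\Phi_0+\xi$ with the Hilbert space ${\mathcal H}'=\C\oplus\mathcal H$. Then $D_{A_0}:{\mathcal H}'\to L^2$ is Fredholm, and has {\em positive} index. For $\Phi\neq0$, set
$$a(\Phi)=-\frac{n}{{\mathcal N}(\Phi)}\sum_{j=1}^n\left(\int_Xda_j\wedge\sigma(\Phi)\right)a_j,\qquad A(\Phi)=A_0-ia(\Phi).$$
The map $a$ is continuous, and is unchanged when $\Phi$ is multiplied by a non-zero constant. Since $\varpi$ has a positive lower bound on the supports of $a_1,\ldots,a_n$, it takes values in a bounded subset of the span of these forms. By Rellich's lemma, the map
$$\Phi\longmapsto D_{A(\Phi)}\Phi-D_{A_0}\Phi$$
from the unit sphere of ${\mathcal H}'$ to $L^2$ is therefore compact, as well as continuous and odd.

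Add an operator of finite rank to $D_{A_0}$ so as to obtain a surjection $P$. This has non-zero kernel, and restricts to an isomorphism $(\ker P)^\perp\to L^2$, whose inverse we call $R$. Then
$$\Phi\longmapsto R\,D_{A(\Phi)}\Phi$$
is an odd compact perturbation of the identity, and sends the unit sphere into the proper closed subspace $(\ker P)^\perp$. By the Leray--Schauder version of the Borsuk--Ulam theorem \cite{Dei}, any such map has a zero. Rescaling this zero so that ${\mathcal N}(\Phi)=1$, we obtain a solution of (\ref{dir}--\ref{curv}), and it is smooth by elliptic regularity.
\end{proof}

\begin{thm}\label{est}
Suppose that $b^+(X)=0$, and that $\mathfrak c$ is standard at infinity and has non-negative index. Then every ALE metric $g$ on $X$ has a unique fundamental form $\omega$, and
$$\K(g)\leq12\pi^2m+4\pi\,c_1(\mathfrak c)\cdot[\omega] .$$
\end{thm}
\begin{proof}
Let $A_n$ and $\Phi_n=z_n\Phi_0+\xi_n$ be given by Lemma \ref{solve}, and set $\sigma_n=\sigma(\Phi_n)$. Substituting (\ref{dir}--\ref{curv}) into (\ref{witten}), we obtain
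\begin{multline}\label{energy}
\int_X\left(|\nabla_{A_n}\Phi_n|^2+\frac s4|\Phi_n|^2\right)d\mu+2n\sum_{j=1}^n\left(\int_Xda_j\wedge\sigma_n\right)^2\\
=12\pi^2m\,|z_n|^2+2\int_XiF_{A_0}\wedge\sigma_n .
\end{multline}
The normalization ${\mathcal N}(\Phi_n)=1$ bounds both the right-hand side and the term containing $s$. Hence
\begin{equation}\label{bounds}
\int_X|\nabla_{A_n}\Phi_n|^2d\mu\leq C,\qquad\left|\int_Xda_j\wedge\sigma_n\right|\leq\frac{C}{\sqrt n}\quad(j\leq n),
\end{equation}
where $C$ denotes various constants independent of $n$.

We have no control on the connections $A_n$, so we pass to the limit using gauge-invariant quantities. The map $v(\Phi)=\sigma(\Phi)/|\Phi|$, with $v(0)=0$, is Lipschitz on each fiber of $\V_+$, and
$$v(z\Phi)=|z|v(\Phi),\qquad|\Phi|=\sqrt8\,|v|,\qquad\sigma=\sqrt8\,|v|v .$$
Put $v_n=v(\Phi_n)$ and $v_0=v(\Phi_0)$. Then $|\nabla v_n|\leq C|\nabla_{A_n}\Phi_n|$ almost everywhere, and $\nabla v_0\in L^2$. Moreover, $v_n-|z_n|v_0$ is bounded point-wise by $C|\xi_n|$, and so belongs to $L^4$. The Kato inequality, (\ref{sob}) and (\ref{bounds}) therefore give
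\begin{equation}\label{four}
\big\|\,v_n-|z_n|v_0\,\big\|_{L^4}\leq C .
\end{equation}
After passing to a subsequence, we may thus assume that $z_n\to z$ and that $v_n\to v_\infty$ in $L^2_{\rm loc}$, where $v_\infty-|z|v_0\in L^4$. It follows that
$$\sigma_n\longrightarrow\phi:=\sqrt8\,|v_\infty|v_\infty\quad\mbox{in }L^1_{\rm loc},$$
and, since $v_0$ is bounded, that
$$\phi-|z|^2\sigma(\Phi_0)\in L^2+L^4 .$$
By (\ref{bounds}), $\int da_j\wedge\phi=0$ for every $j$. The self-dual form $\phi$ is therefore weakly closed, and hence is smooth and harmonic.

Because $\varpi\in L^1\cap L^2$, inequality (\ref{four}) also shows that $\int_{r>R}\varpi|\sigma_n|\,d\mu$ tends to zero as $R\to\infty$, uniformly in $n$. Consequently,
\begin{equation}\label{limits}
|z|^2+\sqrt8\int_X\varpi|\phi|\,d\mu=1,\qquad\int_X\frac s4|\Phi_n|^2d\mu\longrightarrow\frac1{\sqrt2}\int_Xs|\phi|\,d\mu .
\end{equation}
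If $z$ were zero, Lemma \ref{decay} would give $\phi=0$, contradicting the first of these equations. Hence $z\neq0$, and $\omega=\phi/|z|^2$ is a fundamental form. It is unique by the same lemma.

It remains to treat the gradient term. If $B$ is a smooth, compactly supported section of $\Lambda^1\otimes\Lambda^+$, then (\ref{sigma}) implies the point-wise inequality
$$\sqrt2\,|\nabla_{A_n}\Phi_n|^2\geq2\langle\nabla\sigma_n,B\rangle-|B|^2|\sigma_n| .$$
We integrate this, move the derivative onto $B$, and let $n\to\infty$. Taking $B=\chi\nabla\phi/|\phi|$, where $\chi:\hat X\to[0,1]$ is smooth and compactly supported, we find that
$$\liminf_{n\to\infty}\int_X|\nabla_{A_n}\Phi_n|^2d\mu\geq\frac1{\sqrt2}\int_{\hat X}(2\chi-\chi^2)\frac{|\nabla\phi|^2}{|\phi|}\,d\mu .$$
Now let $\chi$ increase to $1$. Discarding the sum of squares in (\ref{energy}) and using (\ref{limits}), we conclude that
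$$|z|^2\,\K(g)\leq12\pi^2m\,|z|^2+2\int_XiF_{A_0}\wedge\phi .$$
Since $iF_{A_0}$ represents $2\pi c_1(\mathfrak c)$, division by $|z|^2$ completes the proof.
\end{proof}

Theorem \ref{est} holds for metrics whose scalar curvature changes sign. We can therefore strengthen it by applying it to the metrics of Proposition \ref{affine}.

\begin{thm}\label{two}
Suppose that $b^+(X)=0$, and that $\mathfrak c_\pm$ are standard at infinity and have non-negative index. Write $c_1(\mathfrak c_\pm)=c\mp E$. Then every ALE metric on $X$ satisfies
$$\K(g)+4\pi\A(E)\leq12\pi^2m+4\pi\,c\cdot[\omega] .$$
\end{thm}
\begin{proof}
Let $\beta$ and $g_\pm$ be as in Proposition \ref{affine}. The metrics $g_\pm$ agree with $g$ near infinity, and so have the same mass. Theorem \ref{est}, applied to the pairs $(g_+,\mathfrak c_+)$ and $(g_-,\mathfrak c_-)$, gives
$$\K(g)\pm2\int\rho\wedge\beta\leq12\pi^2m+4\pi\,(c\mp E)\cdot[\omega\pm\beta] .$$
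The average of these two inequalities is
$$\K(g)+4\pi\,E\cdot[\beta]\leq12\pi^2m+4\pi\,c\cdot[\omega] ,$$
and we need only take the supremum over $\beta$.
\end{proof}

Theorem \ref{A} now follows. Take $\mathfrak c_\pm$ from Lemma \ref{index}. Theorem \ref{two} gives the inequality containing $\A(E)$, while Theorem \ref{est}, applied to $g$ with each of $\mathfrak c_+$ and $\mathfrak c_-$, gives the one containing $|E\cdot[\omega]|$.

\section{Positive Mass Theorems}

We begin with Problem \ref{p1}. The case $N=S^4$ of Theorem \ref{A}, together with (\ref{rigid}), gives the Riemannian version of the mass formula.

\begin{cor}\label{formula}
Suppose that $b_1(X)=b^+(X)=0$, and that $X$ carries an almost-complex structure, standard near infinity, with first Chern class $c_1$. Then every ALE metric on $X$ satisfies
$$m\geq-\frac1{3\pi}\,c_1\cdot[\omega]+\frac1{12\sqrt2\,\pi^2}\int_{\hat X}\left(s|\omega|+\frac{|\nabla\omega|^2}{|\omega|}\right)d\mu .$$
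In particular, if $s\geq0$, then $m\geq-\frac1{3\pi}c_1\cdot[\omega]$, and equality here forces $(g,\omega)$ to be scalar-flat K\"ahler.
\end{cor}

By (\ref{hl}), the first inequality is an equality for every K\"ahler metric with first Chern class $c_1$. A scalar-flat ALE K\"ahler metric therefore minimizes the mass among all ALE Riemannian metrics with $s\geq0$ and the same class $[\omega]$. This applies in particular to the negative-mass examples of \cite{Le88}.

The Penrose inequality (\ref{pen}) generalizes as follows.

\begin{main}\label{B}
Let $(X,g)$ be an asymptotically Euclidean $4$-manifold with $b^+=0$ and $s\geq0$, and let $\omega$ be its fundamental form. Then
$$m\geq\frac1{3\pi}\,\A(E)$$
for every total exceptional class $E$. Equality holds for some such $E$ if and only if $g$ is scalar-flat K\"ahler, with K\"ahler form $\omega$.
\end{main}
\begin{proof}
We have $X=\C^2\#N$, where $N$ is the one-point compactification of $X$. Since $c_1(\C^2)=0$, the inequality and the ``only if'' statement follow from Theorem \ref{A} and (\ref{rigid}).

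Conversely, suppose that $(g,\omega)$ is scalar-flat K\"ahler. Then $X$ is a blow-up of $\C^2$ \cite{HL,Le19}, so $E=-c_1(X)$ is a total exceptional class. By (\ref{hl}) and (\ref{calib}), $3\pi m=E\cdot[\omega]\leq\A(E)$, and equality must hold.
\end{proof}

We next settle Problem \ref{p2}, allowing any negative-definite summand in place of the blow-ups.

\begin{main}\label{C}
Let $X_0$ be the underlying manifold of a Ricci-flat ALE K\"ahler surface, and let $N$ be any closed oriented $4$-manifold with $b^+=0$. Then every ALE metric on $X_0\#N$ with $s\geq0$ has $m\geq0$. If $m=0$, then $b_2(N)=0$ and the metric is Ricci-flat K\"ahler.
\end{main}
\begin{proof}
The real first Chern class of $X_0$ vanishes, so Theorem \ref{A} gives
$$m\geq\frac1{3\pi}\A(E)+\frac1{12\pi^2}\K(g)\geq0 .$$
Suppose that $m=0$. Then $(g,\omega)$ is scalar-flat K\"ahler by (\ref{rigid}), and so $Z=\emptyset$. Since $\A(E)=0$, it follows that $E=0$, which means that $b_2(N)=0$.

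Lemma \ref{index} now provides a spin$^c$ structure of non-negative index with $c_1(\mathfrak c)=0$. Applying Theorem \ref{est} to the metrics $g_\pm$ of Proposition \ref{affine}, we find that $\pm\int\rho\wedge\beta\leq0$ for every sufficiently small, closed, compactly supported $\beta$. Hence $[\rho]=0$. But $\rho$ is now the Ricci form of a scalar-flat K\"ahler metric, and so is closed and anti-self-dual. It also belongs to $L^2$. Lemma \ref{decay} therefore shows that $\rho=0$.
\end{proof}

Finally, these estimates have a consequence for compact manifolds. Let $(N,g)$ be a closed $4$-manifold of positive scalar curvature. For $p\in N$, let $G_p$ be the Green's function of the conformal Laplacian, normalized so that $G_p\sim{\rm dist}(p,\cdot)^{-2}$. Then $G_p^2g$ is a scalar-flat asymptotically Euclidean metric on $N-\{p\}$ \cite{LP}, and we let $m(p)$ denote its mass. The tensor $m\,g$ depends only on the conformal class of $g$; up to a constant factor, it is the canonical metric of Habermann and Jost \cite{HJ,Hab}. The positive mass theorem says that it is non-degenerate unless $N$ is conformal to the round sphere. For definite manifolds, we can bound its volume from below.

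\begin{cor}
Let $(N,g)$ be a closed oriented $4$-manifold with positive scalar curvature and $b^+=0$, and let $e$ be the harmonic representative of a total exceptional class. Then
$$m(p)\geq\frac{\pi}{3\sqrt2}\,|e(p)|$$
for every $p\in N$, and hence
$$\int_Nm^2\,d\mu\geq\frac{\pi^2}{18}\,b_2(N).$$
Equality holds for the reverse-oriented Fubini--Study metric.
\end{cor}
\begin{proof}
The first inequality is conformally invariant, so we may use conformal normal coordinates $y$ at $p$. Then $x=y/|y|^2$ is an asymptotically Euclidean chart for $X=N-\{p\}$. We take $x$ to be positively oriented, so that $y$ is negatively oriented. Since $e$ is anti-self-dual, we can rotate the coordinates so that
$$e(p)=\lambda\,(dy^1\wedge dy^2+dy^3\wedge dy^4),\qquad\lambda=|e(p)|/\sqrt2 .$$
Near $p$ we therefore have $e=d\alpha$, where, in the $x$ coordinates,
$$\alpha=\lambda r^{-4}\alpha_0+O(r^{-4}),\qquad\alpha_0=\frac12\left(x^1dx^2-x^2dx^1+x^3dx^4-x^4dx^3\right).$$
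If $\chi$ is a cut-off function equal to $1$ near infinity, the class $E=[e]$ is represented on $X$ by the compactly supported form $e-d(\chi\alpha)$. The fundamental form satisfies $e\wedge\omega=0$, and $\omega-\omega_0\to0$ at infinity by the interior estimates. Thus
$$E\cdot[\omega]=-\lim_{R\to\infty}\int_{S_R}\alpha\wedge\omega=-\lambda\int_{S_1}\alpha_0\wedge\omega_0=-\pi^2\lambda .$$
Theorem \ref{A} now gives $m(p)\geq\pi\lambda/3$, which is the first claim. The second follows because $\int|e|^2d\mu=-E^2=b_2(N)$.

For the Fubini--Study metric, $G_p^2g$ is the Burns metric, which has mass $\frac1{3\pi}|E\cdot[\omega]|$ by (\ref{hl}). Here $\omega$ is indeed its K\"ahler form, up to sign, because $e(p)$ is $U(2)$-invariant. Equality therefore holds at every point.
\end{proof}

Two limitations of these results should be pointed out. The hypothesis $b^+=0$ holds for all ALE K\"ahler surfaces, but it is essential to our argument, since it ensures that different spin$^c$ structures lead to the same harmonic form. We thus obtain no Penrose inequality for indefinite manifolds. In addition, the cycles in Theorem \ref{B} have real coefficients. In light of \cite{Ta}, it is natural to ask whether they can always be taken to be integral.

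\end{document}
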